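# The bootstrap beyond the central limit theorem: the sharp dimension threshold for high-dimensional maxima

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian approximation for the maximum of $p$ sample means breaks down when $\log p$ exceeds $n^{1/3}$. We prove that Efron's bootstrap remains consistent whenever $\log p=o(n^{1/2})$, with error $O(\log(np)/\sqrt n)$. We assume only sub-Gaussian coordinates and pairwise correlations bounded away from $\pm1$. The covariance may be singular and the data may be discrete. No estimator has a better threshold or, for $p\ge n$, a better rate. Some condition on the correlations is necessary: without one, no estimator is uniformly consistent once $\log p\gtrsim n^{1/3}$.

## 1. Introduction

Let $X_1,\dots,X_n$ be i.i.d. in $\mathbb R^p$, where $n,p\ge3$, with mean $\mu$, variances $\sigma_j^2>0$ and correlation matrix $R$. Put $S=n^{-1/2}\sum_i(X_i-\mu)$. Simultaneous confidence bands and max-tests require the probabilities $P(S\in A)$ for rectangles $A$, meaning products of intervals of any type. The bootstrap estimates them by $P^*(S^*\in A)$, where $P^*$ is probability given the data. Our results cover two choices of $S^*$.

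- **Efron's bootstrap:** $S^*=n^{-1/2}\sum_i(X_i^*-\bar X)$, with the $X_i^*$ drawn from the data with replacement.
- **The third-moment wild bootstrap:** $S^*=n^{-1/2}\sum_iw_i(X_i-\bar X)$, with i.i.d. multipliers independent of the data such that $Ew=0$, $Ew^2=Ew^3=1$ and $Ee^{|w|/B}\le2$.

### Previous results

Austern and Syrgkanis [AS] ask when the bootstrap works without asymptotic normality. For maxima they obtain consistency in a smooth metric when $\log p=o(n^{1/4})$. For rectangle probabilities with light-tailed data, the main results are as follows.

- For arbitrary $R$, the bootstrap is consistent when $\log p=o(n^{1/7})$ [CCK13, CCK17]. This was improved to $o(n^{1/5})$ in [DZ, CCKK22].
- If the smallest eigenvalue of $R$ is bounded below, the range extends to $n^{1/3}$ up to logarithms [CCK23]. With a Stein kernel in addition, Koike [K] obtains second-order expansions.
- Following [FKLZ, GZ], rates near $n^{-1/2}$ for unrestricted $R$ were proved by Lopes and Masini [LM] and by Chernozhukov, Chetverikov, Kato and Koike [CCKK26]. For bounded data, [CCKK26] bounds the Gaussian approximation error by $Cn^{-1/2}\log^{3/2}p\,\sqrt{\log n}$. It removes the last factor when pairwise correlations are bounded away from $\pm1$.

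No argument through Gaussian approximation can pass $n^{1/3}$. Take i.i.d. bounded standardized coordinates with skewness $\kappa>0$. Cramér's theorem gives
$$P(S_1>x)\sim(1-\Phi(x))\,e^{\kappa x^3/(6\sqrt n)}\qquad\text{for }0\le x=o(n^{1/4}).$$
So if $n^{1/3}\ll\log p\ll n^{1/2}$, then $\max_jS_j$ exceeds the median of its Gaussian analogue with probability tending to one.

Past this barrier, Fan, Hall and Yao [FHY] showed that coordinate-by-coordinate bootstrap calibration of $t$-tests is accurate for $\log p=o(n^{1/2})$. Deng [D] obtained conservative coverage by inflating bootstrap quantiles. To our knowledge, consistency for the law of the maximum under general dependence was not known in this range.

### New results

Let $\mathcal P_m=\mathcal P_m(B,\gamma)$, with $0<\gamma<1$, be the class of laws such that for every $j$,
$$E\exp\frac{(X_{1j}-\mu_j)^2}{B^2\sigma_j^2}\le2,\qquad \#\{k:|R_{jk}|>1-\gamma\}\le m .$$
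For $m=1$ the second condition says that $|R_{jk}|\le1-\gamma$ for $j\ne k$. In the statements below, $C$ depends only on $B$ and $\gamma$, and
$$\eta=\frac{\log(np)}{\sqrt n}.$$

**Theorem 1 (bootstrap error).** For every law in $\mathcal P_1$, every rectangle $A$ and $1\le u\le\log n$,
$$P\Big(|P^*(S^*\in A)-P(S\in A)|>C\eta\sqrt u\Big)\le e^{-u}.$$
Consequently $\sup_AE|P^*(S^*\in A)-P(S\in A)|\le C\eta$.

**Corollary 2 (confidence bands).** Let $T=\max_j(a_jS_j+c_j)$ or $T=\max_j(a_j|S_j|+c_j)$, with deterministic $a_j>0$ and $c_j\in\mathbb R$. Let $T^*$ be its bootstrap version, with conditional $q$-quantile $t_q^*$. For every law in $\mathcal P_1$, if $\eta\le1/2$, then
$$E\sup_t|P^*(T^*\le t)-P(T\le t)|+\sup_{0<q<1}|P(T\le t_q^*)-q|\le C\eta\sqrt{\log(1/\eta)} .$$

For the converse, define the minimax risk
$$\mathfrak R_m=\sup_A\ \inf_{\hat\psi}\ \sup_{\mathcal P_m}\ E|\hat\psi(X_1,\dots,X_n)-P(S\in A)|,$$
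where $\hat\psi$ ranges over all estimators.

**Theorem 3 (optimality).** Let $B\ge4$ and $\gamma\le1/2$. There are absolute constants $c>0$ and $n_0$ such that, for $n\ge n_0$:

(a) $\mathfrak R_1\ge c\min\{1,\ \log p/\sqrt n\}$.

(b) If $n\le m\le\sqrt p$, then $\mathfrak R_m\ge c\min\{1,\ \log m\,\sqrt{\log p}/\sqrt n\}$.

Thus **the bootstrap is uniformly consistent over $\mathcal P_1$ if and only if $\log p=o(\sqrt n)$, and it is minimax rate-optimal for all $p\ge n$.** Taking $m=\lfloor\sqrt p\rfloor$ in (b) shows that for unrestricted $R$, the $n^{1/3}$ barrier binds every method.

That obstruction uses very large groups of nearly identical coordinates. Smaller groups cost little.

**Theorem 4 (near-duplicate coordinates).** For every law in $\mathcal P_m$,
$$\sup_AE|P^*(S^*\in A)-P(S\in A)|\le C\big(\eta^2\log^3(4m)\big)^{1/6}.$$

So the exponent $1/2$ persists even if each coordinate has $\exp(n^{o(1)})$ near-duplicates.

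The central step is a comparison theorem, which in the i.i.d. case reads as follows.

**Theorem 5 (three moments suffice).** If two laws in $\mathcal P_1$ have the same mixed moments of orders at most three, their normalized sums satisfy $\sup_A|P(S\in A)-P(S'\in A)|\le C\eta$.

In Theorems 1 and 4 the supremum over $A$ is outside the expectation, whereas several of the earlier bounds have it inside. Corollary 2 gives the uniformity in the threshold that confidence bands need. We do not treat data-dependent rectangles or studentization. Theorems 3(b) and 4 do not match for large $m$.

### Method

Lindeberg's method with a soft maximum [C] loses too much in the smoothing step to give the rate $\eta$. We instead control the *second* differences of the distribution function of a non-Gaussian maximum. Approximate integration by parts shows that this function is nearly semiconvex. It also bounds the probability of a near-tie close to a given level by the comparison error itself. Smoothing at scale $n^{-1/4}$ then has only a second-order cost, and the resulting inequality closes. For the bootstrap, three matching moments control the bias and the second-derivative bound controls the fluctuations.

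We borrow the randomized Lindeberg interpolation of [DZ], moment-matching proxies with a Gaussian component [Z, GZ], and the normal-cone argument of [N, FKLZ]. Logistic smoothing also appears in [CCKK26]. Bounding overlaps by integration by parts is familiar from spin glasses.

Besides textbook facts, we use two published inequalities.

- **Nazarov's inequality** [N; CCK17, Lemma A.1]. If $Z$ is centered Gaussian in $\mathbb R^d$ with all variances at least $1/4$, then $t\mapsto P(\max_j(Z_j-y_j)\le t)$ is $C\sqrt{\log(2d)}$-Lipschitz for every $y$.
- **The moment form of Efron–Stein** [BBLM, Theorem 2, with Jensen's inequality]. Let $\Psi$ be a function of independent variables, and let $\Psi_i$ be its value after resampling the $i$th. Then for $q\ge2$,
$$\|\Psi-E\Psi\|_{L^q}\le C\sqrt q\,\|\mathcal V\|_{L^q},\qquad \mathcal V=\Big(\sum_i(\Psi-\Psi_i)^2\Big)^{1/2}.\tag{1}$$

## 2. Tools

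In Sections 2–4, fix $K\ge2$ and any $L\ge\log(np)$. Write $\eta=L/\sqrt n$ and assume $\eta\le\eta_0$, where $\eta_0=\eta_0(K)$ is small. Constants $C$ depend only on $K$. We write $\|\cdot\|$ for the maximum norm and $\|\cdot\|_1$ for the sum of the absolute entries of a tensor. Put
$$\Delta_sf(t)=f(t+s)+f(t-s)-2f(t).$$

### Arrays

An *array* is a list $\zeta_1,\dots,\zeta_n$ of independent centered vectors in $\mathbb R^p$. Its *sum* is $U=n^{-1/2}\sum_i\zeta_i$. Put $\Sigma=\operatorname{Cov}U$, $U^{(i)}=U-\zeta_i/\sqrt n$ and $\mathcal E_i=\exp(\|\zeta_i\|/(K\sqrt L))$. The array is called:

- *admissible* if $E\mathcal E_i\le K$, $\ n^{-1}\sum_iE\zeta_{ij}^4\mathcal E_i\le K$ and $1/2\le\Sigma_{jj}\le2$ for all $i,j$;
- *separated* if $|\Sigma_{jk}|\le(1-1/K)\Sigma_{jj}$ for all $j\ne k$;
- *divisible* if $U$ has the law of $Z+W$, with $Z\sim N(0,\Sigma/2)$ independent of $W$.

Two arrays *match* if $\zeta_i$ and $\zeta_i'$ have the same moments up to order three for each $i$. Their *hybrid* at $\tau\in[0,1]$ uses $\zeta'_i$ with probability $\tau$ and $\zeta_i$ otherwise, independently over $i$. We denote its sum by $U_\tau$. Hybrids inherit admissibility and separation.

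### Rectangles as maxima

Let $A\ne\emptyset,\mathbb R^p$ be a rectangle. Each finite endpoint gives a *face*, that is, a constraint $\pm x_l\le y$, possibly strict. Once $A$ is fixed, we identify $x$ with its list of at most $2p$ signed coordinates, one per face. Put
$$M(x)=\max_j(x_j-y_j),\qquad G_U(t)=P(M(U)\le t).$$
Then $\{M<0\}\subseteq A\subseteq\{M\le0\}$. In signed coordinates let $r_{jk}=\Sigma_{jk}/\Sigma_{jj}$. For a separated array, $-1\le r_{jk}\le1-1/K$ whenever $j\ne k$.

### Taylor estimates

Call a function $u\ge0$ *stable* if
$$u(x+v)\le u(x)\exp\big(\sqrt n\,\|v\|/(2K\sqrt L)\big)\quad\text{for all }x,v.$$
For a tensor-valued function $H$, write $H\preceq u$ if there are stable functions $u_I\ge|H_I|$, one for each entry, with $\sum_Iu_I\le u$. All test functions below are smooth with bounded derivatives. For a vector field $\phi$, put $\mathcal D\phi=\sum_{j,k}r_{jk}\partial_k\phi_j$.

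**Lemma 6.** (a) Let $U$ be the sum of an admissible array. If $|\phi_j|\le1$ for all $j$ and $\nabla^2\phi\preceq u$, then
$$|E\mathcal D\phi(U)|\le C\sqrt L\,E\|\phi(U)\|_1+Cn^{-1/2}Eu(U)+Cn^{-2}.\tag{2}$$

(b) For matching admissible arrays,
$$\Big|\frac{d}{d\tau}Ef(U_\tau)\Big|\le \frac Cn\,Eu(U_\tau)\qquad\text{if }\nabla^4f\preceq u,\tag{3}$$
$$\Big|\frac{d}{d\tau}Ef(U_\tau)\Big|\le \frac Cn\|E\nabla^4f(U_\tau)\|_1+\frac{C\sqrt L}{n^{3/2}}Eu(U_\tau)\qquad\text{if }\nabla^5f\preceq u.\tag{4}$$

*Proof.* For stable $u$, independence and Jensen's inequality give
$$Eu(U)\ge Eu(U^{(i)})\,E\mathcal E_i^{-1/2}\ge K^{-1/2}Eu(U^{(i)}).\tag{5}$$
Admissibility bounds $n^{-1}\sum_iE|\zeta_{ij}|^r\mathcal E_i^{1/2}$ by $C\kappa_r$, where $\kappa_r=1$ for $r\le4$ and $\kappa_5=\sqrt L$. For $r=5$ this uses $|\zeta_{ij}|\le2K\sqrt L\,\mathcal E_i^{1/2}$.

Let $\xi_i,\xi_i',U^{(i)}$ be independent, with $\xi_i$ and $\xi_i'$ each distributed as the $i$th member of an admissible array. Put $a_{ij}=|\xi_{ij}|+|\xi'_{ij}|$. Stability, (5) and the AM–GM inequality give, for $r\le5$,
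$$\frac1n\sum_iE\Big[a_{ij_1}\cdots a_{ij_r}\sup_{0\le\theta\le1}u\big(U^{(i)}+\theta\xi_i/\sqrt n\big)\Big]\le C\kappa_rEu(U).\tag{6}$$
We apply (6) entry by entry to Taylor remainders.

(a) In $EU_j\phi_j(U)=n^{-1/2}\sum_iE\zeta_{ij}\phi_j(U)$, expand $\phi_j$ about $U^{(i)}$. The linear term is $n^{-1}\sum_{i,k}E[\zeta_{ij}\zeta_{ik}]\,E\partial_k\phi_j(U^{(i)})$. Replace $U^{(i)}$ by $U$ in this term. Both errors are covered by (6) with $r=3$, so
$$\Big|E\sum_j\frac{U_j\phi_j(U)}{\Sigma_{jj}}-E\mathcal D\phi(U)\Big|\le Cn^{-1/2}Eu(U).$$
Since $KL\le\sqrt n$, the inequality $e^x\le1+x+x^2e^{|x|}/2$ gives $Ee^{\pm\sqrt LU_j}\le e^{KL}$. Hence $2p\,E(\|U\|-(K+4)\sqrt L)_+\le n^{-2}$, and (2) follows.

(b) The derivative equals
$$\sum_i\Big\{Ef\big(U_\tau^{(i)}+\zeta_i'/\sqrt n\big)-Ef\big(U_\tau^{(i)}+\zeta_i/\sqrt n\big)\Big\}.$$
Taylor terms of order at most three cancel, so (6) with $r=4$ gives (3). For (4), expand one order further and replace $U_\tau^{(i)}$ by $U_\tau$ in the quartic term, using (6) with $r=5$ for both errors. The entries of $n^{-1}\sum_iE\zeta_i^{\otimes4}$ are bounded by $K$, and likewise for $\zeta'$. ∎

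### The soft maximum

For $\beta>0$ define
$$F=\frac1\beta\log\sum_je^{\beta(x_j-y_j)},\qquad \pi=\nabla F,\qquad Q=\sum_{j\ne k}\pi_j\pi_k.$$
Then $\pi$ is a probability vector and $e^{\beta(F-M)}=1/\max_j\pi_j$. Also
$$\nabla\pi_j=\beta\pi_j(e_j-\pi),\qquad \nabla^2F=\frac\beta2\sum_{j\ne k}\pi_j\pi_k(e_j-e_k)^{\otimes2}.$$

Let $\Lambda(z)=1/(1+e^{-z})$ and $\omega=\Lambda'=\Lambda(1-\Lambda)$. The function $\omega$ is even, $|\omega'|,|\omega''|\le\omega$, and $|\Lambda^{(r)}|\le C\omega$ for $1\le r\le5$.

Set $\lambda=c_0\sqrt{n/L}$, where $c_0=c_0(K)\le1/(24K)$ is small. We always take $0<\alpha\le\beta\le\lambda$ and write
$$\omega_t=\omega(\alpha(F-t)).$$
Each majorant below is a sum of products of at most six positive factors with $2\lambda$-Lipschitz logarithms, such as $\pi_j$, $\sqrt{\pi_j}$ and $\omega_t$. It is therefore stable. Differentiating the formula for $\nabla^2F$ gives
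$$\nabla F\preceq1,\qquad\nabla^rF\preceq C\beta^{r-1}Q\quad(2\le r\le5).\tag{7}$$

Put $d_j=\sum_k(1-r_{jk})\pi_k$. For $\phi_j=c_j\pi_j^\theta h(F)$, direct differentiation gives
$$\mathcal D\phi=\sum_jc_j\pi_j^\theta\big\{(1-d_j)h'(F)+\theta\beta d_jh(F)\big\}.\tag{8}$$
For a separated array,
$$(1-\pi_j)/K\le d_j\le2(1-\pi_j),\qquad\text{so}\qquad Q/K\le\sum_j\pi_jd_j\le2Q.\tag{9}$$

## 3. Regularity of the law of the maximum

Inside expectations, $F$, $Q$ and related functions are evaluated at the sum under consideration.

**Lemma 7.** Let $U$ be the sum of an admissible separated array. For all $s,t\in\mathbb R$:

(a) $EQ\le C\sqrt L/\beta$ and $E\omega_t\le C\sqrt L/\alpha$.

(b) $P(M(U)=t)\le C\eta$.

(c) $\Delta_sG_U(t)\ge-C(Ls^2+\eta)$.

*Proof.* (a) Take $\phi=\pi$ in (2). By (7)–(9),
$$\beta EQ/K\le C\sqrt L+Cn^{-1/2}\beta^2EQ.$$
Since $\beta/\sqrt n\le c_0$, the last term can be absorbed into the left side.

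Next take $\phi=\Lambda(\alpha(F-t))\pi$. Since $\alpha\omega\le\beta\Lambda$, (8) gives $\mathcal D\phi\ge\alpha\omega_t$. Moreover $\nabla^2\phi\preceq C(\alpha^2\omega_t+\beta^2Q)$. Hence
$$\alpha E\omega_t\le C\sqrt L+Cc_0(\alpha E\omega_t+\beta EQ),$$
and we absorb again.

(b) For the rest of the proof take $\alpha=\beta=\lambda$. If $Q\le1/2$, then $\max_j\pi_j\ge1/2$, so $0\le\lambda(F-M)\le\log2$. Therefore
$$|\Lambda(\lambda(t-F))-1\{M\le t\}|\le3\omega_t+2Q,$$
and the same holds with $1\{M<t\}$. By (a), the function $H(t)=E\Lambda(\lambda(t-F))$ is within $C\sqrt L/\lambda\le C\eta$ of both $P(M\le t)$ and $P(M<t)$.

(c) It suffices to treat $H$ and $0<s\le1$. Define
$$h(z)=\int(s-|v|)_+\,\lambda\,\omega(\lambda(t+v-z))\,dv.$$
Then $0<h\le1$, the function $\log h$ is $\lambda$-Lipschitz, and (a) gives $Eh(F)\le Cs^2\sqrt L$. Moreover
$$-h'(z)=\Lambda(\lambda(t+s-z))+\Lambda(\lambda(t-s-z))-2\Lambda(\lambda(t-z)).$$
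So $|h'|\le1$ and $Eh'(F)=-\Delta_sH(t)$. For $\phi=h(F)\pi$ we have
$$\mathcal D\phi\ge h'(F)+\lambda h(F)Q/K-2Q,$$
$$\nabla^2\phi\preceq C\lambda(\omega_{t-s}+\omega_t+\omega_{t+s})+C\lambda^2h(F)Q .$$
In (2), the contribution of $\lambda^2h(F)Q$ is absorbed by $\lambda h(F)Q/K$ when $c_0$ is small. By (a), what remains is $Eh'(F)\le CLs^2+C\eta$. ∎

A Gaussian component gives a two-sided bound. The only exception is the level at which two opposite faces meet.

**Lemma 8.** Let $V$ be the sum of an admissible, separated, divisible array. Let $b_1\le b_2\le\infty$ be the two smallest side lengths of $A$. Then
$$|\Delta_sG_V(t)|\le CLs^2+Cb_2|s|\,1\{|t|+|s|>b_1/2\}.$$

*Proof.* Conditioning on $W$ only translates $A$, so we may take $V=Z$. By approximation, assume that the $p\times p$ covariance is nonsingular. Then $G=G_Z$ is continuous, vanishes for $t\le-b_1/2$, and is smooth for $t>-b_1/2$. Any two of the $p$ coordinates have joint density at most $C$, so the jump of $G'$ at $-b_1/2$ is at most $Cb_2$. It remains to prove $|G''(t)|\le CL$ for $t>-b_1/2$. Absorbing $t$ into $y$, take $t=0$.

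Let $\Gamma$ be the covariance of $Z$ in signed coordinates. For a set $I$ consisting of one face or two non-opposite faces, let $\varphi_I$ be the density of $Z_I$, and put
$$G_I=\varphi_I(y_I)\,P(Z\le y\mid Z_I=y_I).$$
Then $G'=\sum_jG_j$, which is at most $C\sqrt L$ by Nazarov's inequality. The vector $(Z_k-r_{jk}Z_j)_k$ is independent of $Z_j$, so differentiating once more gives
$$G''=-\sum_j\frac{y_j}{\Gamma_{jj}}G_j+\sum_{j\ne k\text{ non-opposite}}(1-r_{jk})G_{\{j,k\}}.$$
By Gaussian decay of $\varphi_I$, the terms involving an index with $|y_j|>3\sqrt L$ total at most $C$. The rest of the first sum is at most $CL$ in absolute value.

For a remaining pair $I$, put $v=\Gamma_{II}^{-1}(Z_I-y_I)$ and
$$E_I=\{v>0,\ Z-\Gamma_{\cdot I}v\le y\}.$$
This event says that the projection of $Z$ onto $\bar A$ in the Mahalanobis norm has Lagrange multipliers supported exactly on $I$. The active constraints are linearly independent, so the multipliers are unique. Hence the events $E_I$ are disjoint.

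The vector $Z-\Gamma_{\cdot I}v$ is independent of $v$ and has the law of $Z$ given $Z_I=y_I$. Thus
$$P(E_I)=G_I\det\Gamma_{II}\int_{(0,\infty)^2}e^{-z\cdot y_I-z^\top\Gamma_{II}z/2}\,dz\ge\frac{G_I}{CL}.$$
Summing gives $\sum_IG_I\le CL$. ∎

## 4. The comparison theorem

Let $D=D(K)\ge12K$ be a large constant, fixed at the end of the proof. The constant $\eta_0$ is chosen after $D$. Put
$$\beta=n^{1/4}/D,\qquad\alpha=n^{1/4}/D^2,\qquad t_0=(\log n)/\alpha .$$
Call a rectangle *regular* if $b_1\ge6t_0$ or $b_2\le6t_0$. Every other rectangle has the form $A_1\setminus A_2$ with $A_2\subset A_1$ both regular: write its shortest side as a difference of two half-lines.

**Proposition 9.** Let $U$ and $V$ be the sums of matching admissible separated arrays, the second of which is divisible. Then
$$\sup_A|P(U\in A)-P(V\in A)|\le C\eta .\tag{10}$$
Moreover, for regular $A$, the function $g=\Lambda(-\alpha F)$ satisfies
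$$|Eg(V)-P(V\in A)|\le C\eta,\qquad\|E\nabla^2g(V)\|_1\le CL,\tag{11}$$
and $\nabla^3g\preceq u$ for some $u$ with $Eu(V)\le C\sqrt{nL}$. Neither $g$ nor the notion of regularity depends on $L$.

*Proof.* Define
$$\rho=\sup_{\tau,A}|P(U_\tau\in A)-P(V\in A)|,\qquad\varepsilon=L/\alpha^2=D^4\eta.$$
Until $D$ is chosen, constants $C$ do not depend on it. For small $\eta_0$ we have $\beta\le\lambda$, and $\sqrt L/\alpha$ is as small as we wish. Also $\beta^2\le\sqrt n$.

Fix a regular $A$, let $U$ now denote any hybrid sum, and let $|t|\le2t_0$. By Lemma 8,
$$|\Delta_sG_V(t)|\le C(Ls^2+\varepsilon)\qquad(|s|\le t_0).\tag{12}$$
Let $\chi$ be an independent random variable with density $\omega$. Then $P(|\chi|/\alpha>t_0)\le2/n\le2\varepsilon$, so
$$E|\Delta_{\chi/\alpha}G_V(t)|\le C\varepsilon.\tag{13}$$

**Step 1: a smoothed second derivative.** Since $\omega''$ is even and has integral zero,
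$$E\omega'(\alpha(M-t))=-\frac12\int\omega''(z)\,\Delta_{z/\alpha}G_U(t)\,dz.$$
We have $|\omega''|\le\omega$ and $|G_U-G_V|\le\rho$. So (13) gives
$$|E\omega'(\alpha(M-t))|\le C(\rho+\varepsilon).\tag{14}$$

**Step 2: near-ties close to level $t$.** Put
$$N=\sum_j\sqrt{\pi_j}-1,\qquad J=E[N\omega_t].$$
Since $N=\sum_j\sqrt{\pi_j}(1-\sqrt{\pi_j})$, we have
$$N\le\sum_j\sqrt{\pi_j}(1-\pi_j)\le2N,\qquad Q\le2N.$$
Also $1=\sum_j\pi_j\le(1+N)\max_j\sqrt{\pi_j}$, so $e^{\beta(F-M)}\le(1+N)^2$. Hence, for any $f$ with $|f'|\le\omega$,
$$|f(\alpha(F-t))-f(\alpha(M-t))|\le\omega_t\big(e^{\alpha(F-M)}-1\big)\le\omega_t\big((1+N)^{2/D}-1\big)\le\frac2DN\omega_t.\tag{15}$$

Take $\phi_j=\sqrt{\pi_j}\,\omega_t$. Then $\|\phi\|_1=(1+N)\omega_t$ and $\nabla^2\phi\preceq C\beta^2(1+N)\omega_t$. By (9), $\sum_j\sqrt{\pi_j}d_j$ lies in $[N/K,4N]$, so (8) gives
$$\mathcal D\phi\ge\alpha\,\omega'(\alpha(F-t))+\Big(\frac{\beta}{2K}-3\alpha\Big)N\omega_t.$$
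Combine (2), (14), (15) with $f=\omega'$, and Lemma 7(a). This yields
$$\Big(\frac\beta{2K}-4\alpha\Big)J\le C\alpha(\rho+\varepsilon)+C\sqrt L\Big(\frac{\sqrt L}\alpha+J\Big).$$
Here $\beta/(2K)\ge6\alpha$, and we may assume $C\sqrt L\le\alpha$. Therefore
$$J\le C(\rho+\varepsilon).\tag{16}$$
Put $g_t=\Lambda(\alpha(t-F))$. Since $E\Lambda(\alpha(t-M))=EG_U(t+\chi/\alpha)$, (15) and (16) give
$$|Eg_t(U)-EG_U(t+\chi/\alpha)|\le CD^{-1}(\rho+\varepsilon).\tag{17}$$

**Step 3: cancellation in the derivatives.** Let $r\in\{2,4\}$. By (7) and the bound $\|\pi^{\otimes r}-\sum_j\pi_je_j^{\otimes r}\|_1\le CQ$,
$$\Big\|\nabla^rg_t+\alpha^r\Lambda^{(r)}(\alpha(F-t))\sum_j\pi_je_j^{\otimes r}\Big\|_1\le C\beta^rQ\,\omega_t.$$
For arbitrary signs $c_j$, take $\phi_j=c_j\pi_j\Lambda^{(r-1)}(\alpha(F-t))$. Then $\|\phi\|_1\le\omega_t$ and $\nabla^2\phi\preceq C\beta^2\omega_t$. By (2), (8) and (9), with the best choice of signs,
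$$\alpha\sum_j\big|E\pi_j\Lambda^{(r)}(\alpha(F-t))\big|\le C\beta J+CL/\alpha .$$
Together with (16), these bounds give
$$\|E\nabla^rg_t(U)\|_1\le C\beta^r(\rho+\varepsilon).\tag{18}$$

**Step 4: interpolation.** We have $\nabla^5g_t\preceq C\alpha\beta^4\omega_t$. By (4), (18) and Lemma 7(a),
$$\Big|\frac d{d\tau}Eg_t(U_\tau)\Big|\le C\frac{\beta^4}n(\rho+\varepsilon+\eta)\le CD^{-4}(\rho+\varepsilon).$$
Put $\psi=G_U-G_V$. Integrate over $\tau$ and use (17) at both ends to obtain
$$|E\psi(t+\chi/\alpha)|\le a:=CD^{-1}(\rho+\varepsilon)\qquad(|t|\le2t_0).\tag{19}$$

**Step 5: removing the smoothing.** Lemma 7(c) and (12) give
$$\Delta_s\psi(t)\ge-C(Ls^2+\varepsilon)\qquad(|t|\le2t_0,\ |s|\le t_0).\tag{20}$$
Average (20) over $s=\chi/\alpha$; the event $|s|>t_0$ costs at most $C\varepsilon$. By symmetry of $\chi$ and (19), $\psi(t)\le a+C\varepsilon$ for all $|t|\le2t_0$.

For a lower bound, use (20) with $t=s$, and then the upper bound just proved at the point $2s$:
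$$\psi(0)\ge2\psi(s)-a-C(Ls^2+\varepsilon)\qquad(|s|\le t_0).$$
Averaging again gives $\psi(0)\ge-3a-C\varepsilon$.

By Lemma 7(b), it follows that $|P(U\in A)-P(V\in A)|\le3a+C\varepsilon$ for regular $A$. Other rectangles cost a factor of two. Thus
$$\rho\le CD^{-1}\rho+C\varepsilon.$$
Choosing $D\ge2C$ proves (10).

The first bound in (11) follows from (13) and (17). The second is (18) with $r=2$. Finally, $\nabla^3g\preceq C\alpha\beta^2\omega_0$, and this majorant has mean at most $C\sqrt{nL}$ by Lemma 7(a). ∎

## 5. Proofs of Theorems 1 and 5 and Corollary 2

Rescale so that $\mu=0$ and $\sigma_j=1$. Constants, including $K$, now depend only on $B$ and $\gamma$. Unless stated otherwise, $L=\log(np)$. The claims are trivial if $\eta>\eta_0$, so assume $\eta\le\eta_0$.

### A divisible proxy

For a centered vector $\xi$, put
$$\xi^\sharp=Z/\sqrt2+2\sum_{l\le\nu}\xi_l .$$
Here $Z\sim N(0,\operatorname{Cov}\xi)$, $\nu\sim\text{Poisson}(1/8)$, the $\xi_l$ are copies of $\xi$, and all are independent. Computing cumulants shows that $\xi^\sharp$ and $\xi$ have the same first three moments. An array of i.i.d. copies of $\xi^\sharp$ is divisible.

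If i.i.d. copies of $\xi$ form an admissible array, so do copies of $\xi^\sharp$, after enlarging $K$. To check this, condition on $\nu$, bound the exponential weight by the product of the individual weights, and use
$$(\xi_j^\sharp)^4\le C\Big(Z_j^4+\nu^3\sum_{l\le\nu}\xi_{lj}^4\Big),\qquad Ee^{2\|Z\|/\sqrt L}\le C,\qquad E\nu^4K^\nu<\infty .$$

Jensen's inequality gives $E\exp(\|X_1\|^2/(B^2L))\le(2p)^{1/L}\le e$. By Cauchy–Schwarz, $(X_i)$ is admissible. It is also separated. Let $S^\sharp$ be the sum of $(X_i^\sharp)$. Comparing both $S$ and $S'$ with $S^\sharp$ by (10) proves **Theorem 5**.

### The bias

Let $v_i=z_i/\sqrt2+v_i'$ be i.i.d. and independent of the data. Here $z_i$ is standard normal, and $v_i'$ is an independent centered variable with values $1\pm\sqrt{3/2}$. Then $v_i$ is sub-Gaussian and $Ev_i^2=Ev_i^3=1$. Put
$$V=n^{-1/2}\sum_iv_iX_i.$$
Unconditionally, $(v_iX_i)$ matches $(X_i^\sharp)$. It is admissible, because $2|v_i|\|X_i\|/\sqrt L\le v_i^2+\|X_i\|^2/L$. So (10) gives
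$$\sup_A|EP^*(V\in A)-P(S\in A)|\le C\eta.\tag{21}$$

### A good event

For any $L\in[\log(np),\eta_0\sqrt n]$, let $\Omega_L$ be the event on which
$$\max_i\|X_i\|\le C_1\sqrt L,\qquad \max_j\frac1n\sum_iX_{ij}^4\le C,$$
$$\|\bar X\|+\max_{j,k}\Big|\frac1n\sum_iX_{ij}X_{ik}-R_{jk}\Big|\le C\sqrt{L/n}.$$
For suitable constants not depending on $L$, we have $P(\Omega_L^c)\le e^{-4L}$. The first and last conditions follow from the sub-Gaussian tail bound, Bernstein's inequality and union bounds.

For the fourth moments, let $T_i=X_{ij}^41\{|X_{ij}|\le C_1\sqrt L\}$ and $\theta=1/(2B^2C_1^2L)$. Then
$$Ee^{\theta T_i}\le1+\theta EX_{ij}^4e^{X_{ij}^2/(2B^2)}\le e^{C\theta}.$$
Hence $P(\sum_iT_i>(C+x)n)\le e^{-\theta nx}\le e^{-cxL}$, because $n\ge L^2$. Taking $x$ large suffices.

### Reduction of the bootstrap to $V$

Condition on data in $\Omega_L$ and put $Y_i=X_i-\bar X$. Efron's array $(Y_i^*)$, its proxy $(Y_i^{*\sharp})$, the wild arrays $(w_iY_i)$, and $(v_iX_i)$ are all admissible and separated for a suitable $K$.

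By Poisson thinning and $\sum_iY_i=0$, the sum of $(Y_i^{*\sharp})$ has the law of a wild bootstrap sum. Its multipliers are $z_i/\sqrt2+2(\nu_i-1/8)$, with independent $\nu_i\sim\text{Poisson}(1/8)$. They are sub-exponential and their first three moments are $0,1,1$.

Every such wild array matches the divisible array $(v_iY_i)$. Let $V^\circ$ be the sum of that array. At most two applications of (10) give, for either bootstrap,
$$\sup_A|P^*(S^*\in A)-P^*(V^\circ\in A)|\le C\eta.$$

Now $V=V^\circ+\sqrt n\,\bar v\bar X$. Since $\sum_iY_i=0$, the Gaussian vector $\sum_iz_iY_i$ is independent of $(\bar z,v'_1,\dots,v'_n)$. Condition on the latter and apply Nazarov's inequality. Replacing $V^\circ$ by $V$ then costs at most $C\sqrt L\,\|\bar X\|\,E|\sqrt n\,\bar v|\le C\eta$. Hence
$$\sup_A|P^*(S^*\in A)-P^*(V\in A)|\le C\eta\qquad\text{on }\Omega_L.\tag{22}$$

### The fluctuations

Let $g$ take values in $[0,1]$ and satisfy $\nabla^3g\preceq u$. Put $\Psi=E^*g(V)$. Define $\Psi_i$ and $\mathcal V$ as in (1), using an independent sample $(X_i')$. We claim that if both samples lie in $\Omega_L$, then
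$$\mathcal V\le\frac C{\sqrt n}\|E^*\nabla^2g(V)\|_1+\frac{C\sqrt L}nE^*u(V).\tag{23}$$

Put $x_{ij}=|X_{ij}|+|X'_{ij}|$. Expand $\Psi$ and $\Psi_i$ about $V^{(i)}$. The linear terms vanish because $Ev_i=0$. Replace $V^{(i)}$ by $V$ in the quadratic terms. Stability and (5) give
$$|\Psi-\Psi_i|\le\frac Cn\sum_{j,k}|E^*\partial_{jk}g(V)|\,x_{ij}x_{ik}+\frac C{n^{3/2}}\sum_{j,k,l}E^*u_{jkl}(V)\,x_{ij}x_{ik}x_{il}.$$
Take the Euclidean norm over $i$ and use the inequalities of Minkowski and Hölder. Since $\sum_ix_{ij}^4\le Cn$ and $\sum_ix_{ij}^6\le CnL$, this proves (23).

### Proof of Theorem 1

Let $A$ be regular and take $g$ from Proposition 9. Given data in $\Omega_{L'}$, the array $(v_iX_i)$ is divisible. Apply that proposition, with both arrays equal to this one, and (23), using $L'$ in place of $L$. We get
$$P(\mathcal V>CL'/\sqrt n)\le2e^{-4L'}\qquad(L\le L'\le\eta_0\sqrt n).$$
Also $\mathcal V\le\sqrt n$ always. So for $2\le q\le3\log n$,
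$$\|\mathcal V\|_{L^q}\le\frac{C(L+q)}{\sqrt n}+\sqrt n\,\big(2e^{-4\eta_0\sqrt n}\big)^{1/q}\le C\eta.$$
By (1) and Markov's inequality, $|\Psi-E\Psi|\le C\eta\sqrt q$ with probability at least $1-e^{-q}$.

By (11), $|\Psi-P^*(V\in A)|\le C\eta$ on $\Omega_L$. With (21), this gives $|E\Psi-P(S\in A)|\le C\eta$. With (22), it gives $|\Psi-P^*(S^*\in A)|\le C\eta$ on $\Omega_L$.

Take $q=u+2$. Any rectangle involves at most two regular ones, so the total failure probability is at most $2e^{-u-2}+e^{-4L}\le e^{-u}$. Integrating the tail up to $u=\log n$, and using $1/n\le\eta$, gives the bound in expectation. ∎

### Proof of Corollary 2

Let $k=\lceil1/\eta\rceil$, and let $t_l$ be the $l/k$-quantile of $T$ for $1\le l<k$. The events $\{T\le t_l\}$ and $\{T<t_l\}$ correspond to at most $2/\eta$ rectangles. Apply Theorem 1 to each with $u=\log(2/\eta^2)\le\log n$. By monotonicity, with probability at least $1-\eta$,
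$$\sup_t|P^*(T^*\le t)-P(T\le t)|\le\delta:=C\eta\sqrt{\log(1/\eta)}.$$
On this event, $t_q^*$ lies between the $(q-\delta)$- and $(q+\delta)$-quantiles of $T$. Quantiles at levels outside $(0,1)$ are read as $\mp\infty$. The atoms of $T$ have mass at most $C\eta$, by (10) and because the coordinates of $S^\sharp$ have no atoms. The coverage bound follows. ∎

## 6. Proof of Theorem 4

Put $\ell=\log(4m)$ and $\delta=(\ell^3\eta^2)^{1/6}$. We may assume that $\delta$ is small. Note that $\ell\eta\le\delta^3$. Take
$$\alpha=\sqrt L/\delta,\qquad\beta=\ell\alpha.$$
Then $\beta\sqrt{L/n}\le\delta^2$, so $\beta\le\lambda$. The arrays of Section 5 are still admissible, conditionally on data in $\Omega_L$ where appropriate. Their covariances are entrywise within $C\sqrt{L/n}$ of $R$. Let $U$ be the sum of any of them.

Write $j\sim k$ if the coordinates underlying faces $j$ and $k$ have absolute correlation greater than $1-\gamma$. Then
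$$1-r_{jk}\ge\gamma1\{j\not\sim k\}-C\sqrt{L/n}.$$
So (2) with $\phi=\pi$ gives
$$E\sum_{j\not\sim k}\pi_j\pi_k\le C\Big(\frac{\sqrt L}\beta+\frac\beta{\sqrt n}+\sqrt{\frac Ln}\Big)\le C\delta.$$
When this sum is at most $1/2$, we have $1/2\le\sum_{j\sim k}\pi_j\pi_k\le2m\max_j\pi_j$. In that case $F-M\le\ell/\beta=1/\alpha$.

Fix a smooth $h:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $g_t=h(\alpha(F-t))$. Then
$$P(M(U)\le t-1/\alpha)-C\delta\le Eg_t(U)\le P(M(U)<t+1/\alpha).\tag{24}$$
Also $\nabla^rg_t\preceq C\alpha\beta^{r-1}$ for $1\le r\le4$. We repeat the comparisons of Section 5 for the test function $g_t$.

- By (3), each comparison of matching arrays costs $C\alpha\beta^3/n=C\delta^2$.
- Replacing $V^\circ$ by $V$ costs $C\alpha\|\bar X\|\le C\delta^2$.
- By (23), $\mathcal V\le C\alpha\beta/\sqrt n\le C\delta$ outside an event of probability $2e^{-4L}$. So (1) with $q=2$ shows that $E^*g_t(V)$ has standard deviation at most $C\delta$.

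Therefore, for each $t$,
$$E|E^*g_t(S^*)-Eg_t(S^\sharp)|+|Eg_t(S)-Eg_t(S^\sharp)|\le C\delta.$$
By (24) and Nazarov's inequality, $Eg_{\pm1/\alpha}(S^\sharp)=P(S^\sharp\in A)+O(\delta)$. Finally, (24) gives
$$Eg_{-1/\alpha}(U)\le P(U\in A)\le Eg_{1/\alpha}(U)+C\delta.$$
Applying this to $S$, and conditionally to $S^*$, completes the proof. ∎

## 7. Proof of Theorem 3

For $k\ge2$ define $t_k$ by $\Phi(t_k)^k=1/2$. Then $t_k\ge c\sqrt{\log k}$. The function $k\log\Phi$ is concave. By Mills' inequality, its slope at $t_k$ is at least $kt_k(2^{1/k}-1)\ge t_k\log2$. Hence
$$\Phi(t_k-s)^k\le2^{-1-st_k}\qquad(s\ge0).\tag{25}$$

### (a) A common random scale

Let $X_i=\sqrt{1+\epsilon_i}\,Z_i$, with independent $\epsilon_i\sim\text{Bernoulli}(\theta)$ and $Z_i\sim N(0,I_p)$. This law lies in $\mathcal P_1$ and has $R=I_p$. Compare $\theta_0=1/2$ with $\theta_1=1/2+1/(4\sqrt n)$. The $\chi^2$-divergence between the two laws of $(\epsilon_i)_{i\le n}$ is at most $e^{1/4}-1$. So the laws of the samples are within $1/2$ in total variation.

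Take $A=(-\infty,t_p\sqrt{3/2}\,]^p$. Then $P_\theta(S\in A)=Ef(\text{Bin}(n,\theta))$, where
$$f(x)=\Phi\Big(t_p\sqrt{\tfrac{3/2}{1+x/n}}\Big)^p$$
is decreasing. For $\theta\in[\theta_0,\theta_1]$ and large $n$, the local de Moivre–Laplace theorem gives
$$-\frac d{d\theta}P_\theta(S\in A)=n\sum_lP(\text{Bin}(n-1,\theta)=l)\{f(l)-f(l+1)\}\ge c\sqrt n\,\{f(n/2)-f(n/2+\sqrt n)\}.$$
By (25), the last difference is at least $c\min\{1,t_p^2/\sqrt n\}$. Integrating over $\theta$, the two values of $P_\theta(S\in A)$ differ by at least $c\min\{1,\log p/\sqrt n\}$. Le Cam's two-point inequality proves (a).

### (b) Hidden rare events

The classes increase with $m$ and the bound is capped at one, so we may assume $\log m\le n$. Put
$$k=\lfloor\sqrt p\rfloor,\qquad\theta=\frac{\log m}{32},\qquad q=\frac\theta n.$$
Given $q_1,\dots,q_m\in\{q,2q\}$, define $km$ coordinates of one observation by
$$X_{(a,b)}=Z_a-\epsilon_b\qquad(a\le k,\ b\le m).$$
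Here $Z_a\sim N(0,1)$ and $\epsilon_b\sim\text{Bernoulli}(q_b)$ are all independent. Fill any remaining coordinates with independent standard normals. Coordinates with different $a$ have correlation between $0$ and $2q\le1/16$, so these laws lie in $\mathcal P_m$.

Let $N_b$ count the observations with $\epsilon_b=1$. Then
$$\max_{a,b}S_{(a,b)}\overset d=\max_aZ_a+n^{-1/2}\max_b(nq_b-N_b),$$
with the two terms independent. Take $A=\{\max_{a,b}x_{(a,b)}\le t_k+\theta/\sqrt n\}$.

Under the null, all $q_b=q$. Then $nq_b-N_b\le\theta$ for every $b$, so $P(S\in A)\ge1/2$.

Under the alternative prior, set $q_b=2q$ with probability $m^{-3/4}$, independently over $b$. With prior probability tending to one, at least $m^{1/4}/2$ indices have $q_b=2q$. Each of them has $N_b=0$ with probability $(1-2q)^n\ge e^{-4\theta}=m^{-1/8}$, in which case $nq_b-N_b=2\theta$. For such parameters, (25) and $m\ge n$ give
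$$P(S\in A)\le2^{-1-\theta t_k/\sqrt n}+e^{-m^{1/8}/2}\le\frac12-\Delta,\qquad\Delta=c\min\Big\{1,\frac{\log m\sqrt{\log p}}{\sqrt n}\Big\}.$$

The two hypotheses are indistinguishable even if all the Bernoulli variables are observed. For one index $b$,
$$\chi^2\big(\text{Bernoulli}(2q)^{\otimes n}\,\big\|\,\text{Bernoulli}(q)^{\otimes n}\big)=\Big(1+\frac q{1-q}\Big)^n-1\le m^{1/16}.$$
So the $\chi^2$-divergence of the full mixture from the null is at most
$$\big(1+m^{-3/2}m^{1/16}\big)^m-1\longrightarrow0.$$
Thresholding any estimator at $1/2-\Delta/2$ gives a test whose two error probabilities sum to at least $1-o(1)$. Its worst-case risk is therefore at least $(1-o(1))\Delta/4$. ∎
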